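\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\rank}{\operatorname{rank}}

\title[Unsolvability of the Minimal Genus Problem]
{Unsolvability of the Minimal Genus Problem in Symplectic Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we construct a closed symplectic four-manifold with free
abelian fundamental group whose smooth minimal genus function is not
computable, even on a line of homology classes which are all
represented by locally flat spheres. This comes from an exact formula,
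which expresses the minimal genus of certain classes as the optimum of
a low-rank completion problem over the integers. To obtain the formula,
we show that adjunction inequalities in finite covers can force an
embedded surface to carry prescribed one-cycles.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Intro}

In this paper, we show that the minimal genus problem for smooth
four-manifolds has no algorithmic solution, for a reason which is
invisible to locally flat surfaces. Our lower bounds rest on the
adjunction inequalities of \cite{KM}, \cite{MST}, \cite{OSThom}. They
take their cue from the higher type inequalities of Ozsv\'ath and
Szab\'o \cite{OSHigher}, in which the bound for a surface $F\subset X$
depends on the map $H_1(F)\to H_1(X)$. There the kernel of this map is
part of the hypothesis. Here its image is part of the conclusion.

Throughout, manifolds are oriented, and embedded surfaces are closed
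and connected. For a smooth four-manifold $X$ and a class
$\alpha\in H_2(X;\Z)$, let $g_X(\alpha)$ be the least genus of a
smoothly embedded surface representing $\alpha$. We write
$\N=\{0,1,2,\dots\}$. The simplest form of our result is this.

\begin{theorem}
\label{thm:Uncomputable}
There is a closed symplectic four-manifold $X$ with $b_2^+(X)>1$ and
free abelian fundamental group, and there are classes
$\alpha,\beta\in H_2(X;\Z)$, with the following properties. For every
$n\in\N$, the class $\alpha+n\beta$ is represented by a locally flat
embedded sphere; but the function
$$n\longmapsto g_X(\alpha+n\beta)$$
is not computable.
\end{theorem}

In particular, no computable lower bound, whether it comes from gauge
theory or from anywhere else, is sharp for all classes in $X$.

\begin{remark}
Surveys of the minimal genus problem can be found in \cite{DL} and
\cite{SS}. For \emph{maps} of surfaces to finite complexes, the problem
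was shown to be undecidable by Kastenholz and Pedron \cite{KP}. That
kind of undecidability belongs to homotopy theory, and it cannot be at
work in Theorem~\ref{thm:Uncomputable}, where the group is abelian and
the classes are spherical. The question raised in \cite{OSHigher},
whether there are basic classes of positive dimension when $b_1=0$ and
$b_2^+>1$, has recently been answered in the negative by He, Li and
Wang \cite{HLW}. Theorem~\ref{thm:Uncomputable} concerns the problem
which lies behind that question, namely how far such inequalities can
go towards determining $g_X$. We obtain nothing when $X$ is simply
connected.
\end{remark}

One can in fact prescribe the genus along the line. A function
$\varphi\colon\N\to\N$ is \emph{upper semicomputable} if the set of
pairs $(n,i)$ with $\varphi(n)<i$ is recursively enumerable.

\begin{theorem}
\label{thm:Realization}
Let $\varphi\colon\N\to\N$ be bounded and upper semicomputable. Then
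there are a closed symplectic four-manifold $X$ with $b_2^+(X)>1$ and
free abelian fundamental group, classes $\alpha,\beta\in H_2(X;\Z)$,
and an integer $h$, such that
$$g_X(\alpha+n\beta)=h+\varphi(n)\qquad\text{for all }n\in\N.$$
Each class $\alpha+n\beta$ is represented by a locally flat embedded
sphere.
\end{theorem}

Theorem~\ref{thm:Uncomputable} is the case where $\varphi$ is $0$ on a
recursively enumerable, non-recursive set and $1$ elsewhere.
Semicomputability cannot be dropped, since one can list the locally
flat surfaces in the subdivisions of a smooth triangulation of $X$.

Both theorems come from a formula for $g_X$. Let $V=\Z^k$, and fix
primitive vectors $u_1,\dots,u_r\in V$, where $k,r\geq 1$. For
$w=(w_1,\dots,w_r)\in V^r$, put
$$\rho(w)=\min_{t\in\Z^r}\ \rank(w_1+t_1u_1,\dots,w_r+t_ru_r).$$
Thus $\rho(w)$ is the least rank of a subgroup of $V$ which meets each
of the lines $w_j+\Z u_j$.

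\begin{theorem}
\label{thm:Formula}
Given primitive vectors $u_1,\dots,u_r\in V$, there are a closed
symplectic four-manifold $X$ with $b_2^+(X)>1$ and $\pi_1(X)=V$, a
homomorphism $\Phi\colon V^r\to H_2(X;\Z)$, and a class
$\sigma\in H_2(X;\Z)$, such that
$$g_X(\Phi(w)+\sigma)=\rho(w)\qquad\text{for all }w\in V^r.$$
Each class $\Phi(w)+\sigma$ is represented by a locally flat embedded
sphere.
\end{theorem}

\noindent{\bf Theorem~\ref{thm:Formula} $\Rightarrow$
Theorem~\ref{thm:Realization}.}
Choose $D\geq 1$ with $\varphi\leq D$. For $i=1,\dots,D$, the set
$\Omega_i=\{n\mid\varphi(n)<i\}$ is recursively enumerable.
Proposition~\ref{prop:Diophantine} below gives a collection of lines in
a lattice $V_i$, with fixed directions and with base points depending
affinely on $n$, for which $\rho$ equals a constant $h_i$ when
$n\in\Omega_i$ and equals $h_i+1$ otherwise. Regard all of these lines
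as lying in $V=\bigoplus V_i$, and write their base points as
$w^0+nw^1$. Each line lies in one summand, so the ranks add:
$$\rho(w^0+nw^1)=\sum_i h_i+\#\{i\mid n\notin\Omega_i\}
=\sum_i h_i+\varphi(n).$$
Now take $\alpha=\Phi(w^0)+\sigma$ and $\beta=\Phi(w^1)$.
\hfill$\Box$
\medskip

The lower bound in Theorem~\ref{thm:Formula} is an instance of a
general property of the knot surgery of Fintushel and Stern \cite{FS}.

\begin{defn}
Let $Y$ be a closed, connected symplectic four-manifold. Let
$R_1,\dots,R_p\subset Y$ be disjoint Lagrangian tori with tubular
neighborhoods $\nu(R_i)$, and let $Y^0$ be the complement of these
neighborhoods. Suppose that each $H_1(\partial\nu(R_i);\Z)$ is given a
basis $c_i,m_i,\ell_i$, where $\ell_i$ is the meridian of $R_i$. We
call this an \emph{admissible system} if each $[R_i]$ is non-zero in
$H_2(Y;\R)$ and each $m_i$ is null-homotopic in $Y^0$.
\end{defn}

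Let $J\subset S^3$ be a fibered knot with exterior $E$. We form $Y_J$
by replacing each $\nu(R_i)$ with $S^1\times E$. The circle factor, the
meridian of $J$, and the longitude of $J$ are glued to $\pm c_i$,
$m_i$, and $\ell_i$ respectively, with the sign chosen to match
orientations. As we recall in Section~\ref{sec:Covers}, $Y_J$ is
symplectic, and its fundamental group, homology and intersection form
are identified with those of $Y$.

Suppose that $N\subset Y$ is a compact three-manifold whose boundary is
a union of some of the $R_i$. Intersection with $N$ takes a class
$\alpha\in H_2(Y)$ to a class in $H_1(Y,\partial N)$. If
$\alpha\cdot[R_i]=0$ for all $i$, this relative cycle can be closed up
inside $\partial N$, and we obtain
$$\alpha\cap N\in H_1(Y)/H_1(\partial N).$$
Here we divide by the image of $H_1(\partial N)$.

\begin{theorem}
\label{thm:Carry}
Let $Y$ be a closed, connected symplectic four-manifold with
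$b_2^+(Y)>1$, equipped with an admissible system of tori, and let $J$
be a fibered knot of genus $\gamma$. Let $F\subset Y_J$ be a smoothly
embedded surface of genus $g$ with
\begin{equation}
\label{eq:Small}
2\max(g,1)-2-[F]\cdot[F]<2\gamma.
\end{equation}
Then $[F]\cdot[R_i]=0$ for all $i$, and for every $N$ as above, the
class $[F]\cap N$ lies in the image of
$$H_1(F)\longrightarrow H_1(Y)/H_1(\partial N).$$
\end{theorem}

\begin{remark}
Finite covers were used by Friedl and Vidussi \cite{FV} to strengthen
the adjunction inequality in circle bundles over three-manifolds. The
covers used here depend on the surface: they are the abelian ones to
which it lifts. Bounds for the genus by the rank of a matrix also arise
from cup products, see for example \cite{BKM}; such bounds vanish on
spherical classes.
\end{remark}

The paper is arranged in the following way. Section~\ref{sec:Examples}
contains examples of the function $\rho$, including those which encode
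Diophantine equations. In Section~\ref{sec:Reduction}, we list the
properties of an auxiliary symplectic manifold $Y$, and combine them
with Theorem~\ref{thm:Carry} to obtain Theorem~\ref{thm:Formula}.
Theorem~\ref{thm:Carry} is proved in Section~\ref{sec:Covers}. We build
$Y$ in Section~\ref{sec:Construction}, and we exhibit the
genus-minimizing surfaces in Section~\ref{sec:Surfaces}. The locally
flat spheres are supplied in Section~\ref{sec:Spheres}.

\section{Examples}
\label{sec:Examples}

We describe a collection of lines by listing the vectors $w_j+tu_j$,
with the understanding that each line has its own parameter $t\in\Z$.

\subsection{Divisibility}
In $V=\Z^3$, with basis $e_1,e_2,e_3$, consider the two lines
$$e_1+te_2,\qquad ae_1+be_2+te_3.$$
Then $\rho=1$ if $b$ is a multiple of $a$, and $\rho=2$ otherwise.
Theorem~\ref{thm:Formula} therefore gives a symplectic four-manifold
with fundamental group $\Z^3$, and an affine plane of classes indexed
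by $(a,b)$, in which the classes represented by smooth tori are exactly
those with $a\mid b$.

\subsection{Diophantine equations}
Rank minimization over $\Z$ was shown to be undecidable by Buss,
Frandsen and Shallit \cite{BFS}, by encoding polynomial equations in
it. We need a version of their idea in which each column has just one
free parameter.

\begin{prop}
\label{prop:Diophantine}
Let $\Omega\subset\N$ be recursively enumerable. There are a lattice
$V$, primitive vectors $u_1,\dots,u_r\in V$, elements
$w^0,w^1\in V^r$, and an integer $h$, such that $\rho(w^0+nw^1)$ equals
$h$ for $n\in\Omega$ and equals $h+1$ for $n\in\N-\Omega$.
\end{prop}

\begin{proof}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat},
there is a polynomial $Q$ with integer coefficients such that
$n\in\Omega$ if and only if $Q(n,\cdot)$ has an integer zero. Introduce
an unknown for each input of $Q$, for each of its coefficients, and for
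each sum or product formed in evaluating it. This gives a system in
unknowns $x_1,\dots,x_p$ whose equations have the form $x_ax_b=x_c$ or
$\sum a_ix_i=b$. The parameter $n$ occurs only in the equation
$x_1=n$, and the last equation sets the value of $Q$ equal to zero. The
system is solvable over $\Z$ exactly when $n\in\Omega$. Without its
last equation, it is always solvable.

Let $V$ have basis $e_1,\dots,e_p,e_1',\dots,e_p',y,y',z$, and take the
lines
\begin{enumerate}
\item[(L-1)] $e_i+ty$ and $e_i'+ty'$, for each $i$;
\item[(L-2)] $e_i+e_i'+t(y+y')$, for each $i$;
\item[(L-3)] $e_a'-e_c+t(y'+e_b)$, for each equation $x_ax_b=x_c$;
\item[(L-4)] $\sum a_ie_i+by+tz$, for each equation $\sum a_ix_i=b$.
\end{enumerate}
The directions are primitive and independent of $n$, and the base
points are affine in $n$.

Choose points $e_i+x_iy$ and $e_i'+x_i'y'$ on the lines (L-1). They are
independent, so $\rho\geq 2p$. Their rational span $W$ consists of the
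vectors
$$\sum\xi_ie_i+\sum\xi_i'e_i'+\Big(\sum\xi_ix_i\Big)y
+\Big(\sum\xi_i'x_i'\Big)y'.$$
The point with parameter $t$ on a line (L-2) lies in $W$ exactly when
$t=x_i=x_i'$. For (L-3) the condition is that $t=x_a'$ and $tx_b=x_c$.
For (L-4) it is that $t=0$ and $\sum a_ix_i=b$. Hence $\rho=2p$ if and
only if the system has an integer solution. In any case we can make $W$
meet all the lines but one, so $\rho\leq 2p+1$.
\end{proof}

\section{From One-Cycles to the Genus Formula}
\label{sec:Reduction}

Here we deduce Theorem~\ref{thm:Formula} from Theorem~\ref{thm:Carry}
and two propositions. The first is proved in
Sections~\ref{sec:Construction} and \ref{sec:Surfaces}, and the second
in Section~\ref{sec:Spheres}. We write $H_2(V)$ for the homology of the
group $V$.

\begin{prop}
\label{prop:Model}
Given primitive vectors $u_1,\dots,u_r\in V$, there is a closed
symplectic four-manifold $Y$ with $b_2^+(Y)>1$ and $\pi_1(Y)=V$,
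together with an admissible system $R_1,R_1',\dots,R_r,R_r'$, a
homomorphism $\Phi\colon V^r\to H_2(Y)$, and a class $\sigma$, such
that the classes $\alpha(w)=\Phi(w)+\sigma$ have the following
properties.
\begin{enumerate}
\item $\alpha(w)$ has square $-2r-2$, and it maps to zero in $H_2(V)$.
\item $\alpha(w)$ is represented by a smoothly embedded surface of
genus $\rho(w)$ in $Y^0$.
\item For each $j$ there is a three-manifold $N_j\subset Y$ with
boundary $R_j\cup R_j'$. The image of $H_1(\partial N_j)$ in $V$ is
$\Z u_j$, and
$$\alpha(w)\cap N_j=\pm w_j\in V/\Z u_j.$$
\item $Y^0$ has a simply connected submanifold of codimension zero
which carries classes $S_0$ and $f$ with $S_0^2=-2$, $S_0\cdot f=1$ and
$f^2=0$. Both are orthogonal to $\alpha(w)-S_0$.
\end{enumerate}
\end{prop}

\begin{prop}
\label{prop:Spheres}
Let $X$ be a smooth four-manifold with $\pi_1(X)=V$. Suppose that a
simply connected submanifold of codimension zero carries classes
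$S_0,f$ with $S_0^2=-2$, $S_0\cdot f=1$ and $f^2=0$. Let
$\alpha_0\in H_2(X)$ have even square, be orthogonal to $S_0$ and $f$,
and map to zero in $H_2(V)$. Then $\alpha_0+S_0$ is represented by a
locally flat embedded sphere.
\end{prop}

\noindent{\bf Proof of Theorem~\ref{thm:Formula}.}
Take $Y$ from Proposition~\ref{prop:Model}, choose a fibered knot $J$
of genus $\gamma>k+r$, and let $X=Y_J$. Since $X$ contains $Y^0$,
property (2) gives $g_X(\alpha(w))\leq\rho(w)$. Properties (1) and (4),
with Proposition~\ref{prop:Spheres}, give the locally flat spheres.

Let $F\subset X$ be a smoothly embedded surface of genus $g$ in the
class $\alpha(w)$. We must show that $g\geq\rho(w)$. As
$\rho(w)\leq k$, we may assume that $g\leq k$. Then
$$2\max(g,1)-2-[F]\cdot[F]\leq 2k+2r<2\gamma,$$
so Theorem~\ref{thm:Carry} applies. Let $H\subset V$ be the image of
$H_1(F)$. By property (3), $w_j\in H+\Z u_j$ for every $j$. In other
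words, $H$ meets all the lines $w_j+\Z u_j$, and so
$$\rank H\geq\rho(w).$$
On the other hand, $[F]$ maps to zero in $H_2(V)$, so the cup product
of any two classes in $H^1(X;\Q)$ vanishes on $[F]$. The image of
$H^1(X;\Q)$ in $H^1(F;\Q)$ is therefore isotropic, and has dimension at
most $g$. This dimension is $\rank H$, so $g\geq\rho(w)$.
\hfill$\Box$

\section{Knot Surgery and Finite Covers}
\label{sec:Covers}

This section contains the proof of Theorem~\ref{thm:Carry}. All the
gauge theory we need is contained in the following statement.

\begin{theorem}
\label{thm:Adjunction}
(\cite{T1}, \cite{T2}, \cite{KM}, \cite{MST}, \cite{OSThom})
Let $X$ be a closed symplectic four-manifold with $b_2^+(X)>1$ and
canonical class $K$. Every smoothly embedded surface $F\subset X$ of
genus $g>0$ satisfies
$$|\langle K,[F]\rangle|+[F]\cdot[F]\leq 2g-2.$$
\end{theorem}

Indeed, Taubes showed that $K$ is a basic class and that $X$ has simple
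type. The inequality is then due to Kronheimer--Mrowka and
Morgan--Szab\'o--Taubes for non-negative square, and to
Ozsv\'ath--Szab\'o for negative square. It is the case of negative
square which enters Theorem~\ref{thm:Formula}.

There is a degree one map $E\to S^1\times D^2$ which is a
diffeomorphism on the boundary, takes the longitude of $J$ to
$\partial D^2$, and induces an isomorphism on homology. Using it at
each torus of an admissible system, we obtain a degree one map
$$\kappa\colon Y_J\longrightarrow Y$$
which is the identity on $Y^0$.

\begin{lemma}
\label{lemma:Kappa}
The map $\kappa$ induces isomorphisms on fundamental groups and on
homology, and it preserves intersection forms. If $\widetilde Y\to Y$
is a connected finite cover, then the components of the preimages of
the $R_i$ form an admissible system in $\widetilde Y$, and the
corresponding cover of $Y_J$ is $\widetilde Y_J$.
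\end{lemma}

\begin{proof}
The assertion about homology follows from the Mayer--Vietoris sequence,
and intersection forms are preserved because $\kappa$ has degree one.
The group $\pi_1(E)$ is normally generated by the meridian of $J$,
which is glued to the null-homotopic curve $m_i$. So $\pi_1(E)$ maps
trivially to $\pi_1(Y_J)$. By van Kampen's theorem, $\pi_1(Y_J)$ is
then the quotient of $\pi_1(Y^0)$ by the $\ell_i$, which is $\pi_1(Y)$.

It also follows that, over $\nu(R_i)$ or $S^1\times E$, each component
of a covering space unwraps only the circle factor $c_i$. This
identifies the cover of $Y_J$ with $\widetilde Y_J$. The
null-homotopies of the $m_i$ lift. Each lifted torus is Lagrangian, and
it is non-zero in real homology since it projects to a non-zero
multiple of some $[R_i]$.
\end{proof}

From now on we suppress $\kappa$ when speaking of homology classes. The
next lemma combines Gompf's perturbation of Lagrangian surfaces
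\cite{Gompf} with the symplectic form of knot surgery \cite{FS}. Fix
orientations on the $R_i$.

\begin{lemma}
\label{lemma:Canonical}
Let $e\in H^2(Y;\R)$ be non-zero on each $[R_i]$, and let $\epsilon_i$
be the sign of $\langle e,[R_i]\rangle$. Then $Y_J$ has a symplectic
form with canonical class
$$K_Y+2\gamma\sum_i\epsilon_i\PD[R_i].$$
\end{lemma}

\begin{proof}
Represent $e$ by a closed form $\tau$. After adding exact forms
supported near the tori, we may assume that $\tau$ restricts to an area
form on each of them. If $\omega$ is the symplectic form of $Y$ and
$\delta>0$ is small, then $\omega+\delta\tau$ is symplectic with
canonical class $K_Y$, and it makes each $\epsilon_iR_i$ a symplectic
torus.

Let $M$ be the zero-surgery on $J$. It fibers over the circle, and the
core of the surgery is a section. By \cite{Thurston}, $S^1\times M$ has
a symplectic form for which the fibers and the torus
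$S^1\times(\text{core})$ are symplectic. Multiplying the form by a
non-zero constant preserves the orientation of $S^1\times M$, and lets
us prescribe both the orientation and the area of this torus. Hence
$Y_J$ is a symplectic sum \cite{Gompf} of $Y$ with copies of
$S^1\times M$.

The almost complex structures of $Y$ and $Y_J$ agree up to homotopy on
$Y^0$. The canonical classes therefore differ by classes coming from
the groups $H^2(S^1\times E,\partial)\cong\Z$, which are generated by
the $\PD[\epsilon_iR_i]$. The coefficient is found by evaluating on a
fiber of $E$. This fiber replaces a meridian disk, and so lowers the
Euler characteristic by $2\gamma$.
\end{proof}

A generic $e$ satisfies the hypothesis of the lemma, so $Y_J$ is always
symplectic.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:Carry}.}
Adding a trivial handle if $F$ is a sphere, we may assume that $g>0$.
Let $H\subset H_1(Y)$ be the image of $H_1(F)$, fix an integer
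$d\geq 1$, and put $\Gamma=H+dH_1(Y)$. Let $\widetilde Y\to Y$ be the
finite cover with group $H_1(Y)/\Gamma$. Then $F$ lifts
diffeomorphically to a surface $\widetilde F\subset\widetilde Y_J$ with
the same genus and square. Let $\widetilde R_a$ run through the lifted
tori, and put $n_a=[\widetilde F]\cdot[\widetilde R_a]$.

We claim that every $n_a$ is zero. Choose $e\in H^2(\widetilde Y;\R)$
which is non-zero on all the $[\widetilde R_a]$, and so close to
$\PD[\widetilde F]$ that the resulting signs satisfy
$\epsilon_an_a=|n_a|$. Applying Lemma~\ref{lemma:Canonical} to $e$ and
to $-e$, we get two symplectic forms on $\widetilde Y_J$ whose
canonical classes $K_+$ and $K_-$ satisfy
$$\langle K_+-K_-,[\widetilde F]\rangle=4\gamma\sum_a|n_a|.$$
Since $b_2^+(\widetilde Y)\geq b_2^+(Y)>1$,
Theorem~\ref{thm:Adjunction} and Inequality~\eqref{eq:Small} show that
$|\langle K_\pm,[\widetilde F]\rangle|<2\gamma$. Hence
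$\sum|n_a|<1$, proving the claim. The case $d=1$ says that
$[F]\cdot[R_i]=0$.

Now perturb the map $\kappa|_F\colon F\to Y$ to be transverse to $N$
and to $\partial N$, and let $C\subset F$ be the preimage of $N$. The
lift of this map to $\widetilde Y$ takes $C$ to a one-chain whose
boundary lies on the tori $\widetilde R_a$ over $\partial N$. The
signed number of boundary points on $\widetilde R_a$ is $\pm n_a=0$.
So we can close up the chain by arcs in these tori, obtaining a cycle
in $\widetilde Y$. Its projection to $Y$ represents $[F]\cap N$.
Being the projection of a cycle, it has its homology class in $\Gamma$.

Thus, in the finitely generated abelian group
$H_1(Y)/(H+H_1(\partial N))$, the image of $[F]\cap N$ is divisible by
every $d\geq 1$. It is therefore zero.
\hfill$\Box$

\section{The Symplectic Manifold $Y$}
\label{sec:Construction}

We obtain $Y$ from a product of surfaces $\Sigma\times B$. The
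fundamental group is cut down by sums with elliptic surfaces, following
Gompf \cite{Gompf}, and the vectors $u_j$ enter through Luttinger
surgeries \cite{Luttinger}, \cite{ADK}.

\subsection{The surfaces}
Start with a closed surface of genus $k$, with standard curves
$a_i,b_i$. Killing the elements $b_i$ and $[a_i,a_j]$ of its
fundamental group leaves $V$, with the $a_i$ as a basis. Represent
these elements by generic immersed loops. We now replace some small
disks, disjoint from the $a_i$, by punctured tori. We do this at each
self-crossing of a loop, and remove the crossing by sending one strand
over the new handle. We do it at one more point of each loop, and send
the loop once over that handle, so that it becomes non-separating.
Finally, we do it at one point away from all the loops.

Call the resulting surface $\Sigma$. Let $d_1,\dots,d_q$ be the
modified loops, together with two standard curves on each of the new
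punctured tori. Each $d_l$ is a non-separating simple closed curve, and
$$\pi_1(\Sigma)/\langle\!\langle d_1,\dots,d_q\rangle\!\rangle=V.$$
Let $d_l'$ be a parallel copy of $d_l$. Let $\mu$ be one of the
standard curves on the last punctured torus, and let $\mu'$ be a
parallel copy of $\mu$. Write $\Sigma'$ for the complement of that
punctured torus. The curves $a_i$ define an embedding
$$\iota\colon V\longrightarrow H_1(\Sigma')$$
onto an isotropic direct summand, which splits the map
$H_1(\Sigma')\to V$.

Any basis of an isotropic direct summand of $H_1(\Sigma')$ is
represented by disjoint simple closed curves in $\Sigma'$. For it
extends to a symplectic basis, and the mapping class group surjects
onto the symplectic group. In particular, we can choose a simple closed
curve $c_j\subset\Sigma'$ in the class $\iota(u_j)$, and a simple
closed curve $c_j^*\subset\Sigma'$ which crosses it once.

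Let $B$ be a closed surface of genus $r+q$, with standard curves
$\theta_i,\theta_i^*$. For $j\leq r$, let $\lambda_j$ be a parallel
copy of $\theta_j$, and let $\eta_j$ be a parallel copy of
$\theta_j^*$.

\subsection{The sums}
Consider the following tori in $\Sigma\times B$, where $1\leq j\leq r$
and $1\leq l\leq q$:
\begin{gather*}
T_j=c_j\times\theta_j,\qquad A_j=\mu\times\theta_j,\qquad
A_j^*=\mu'\times\theta_j^*,\\
A_{r+l}=d_l\times\theta_{r+l},\qquad
A_{r+l}^*=d_l'\times\theta_{r+l}^*.
\end{gather*}
They are disjoint, they are Lagrangian for a product symplectic form,
and their real homology classes are linearly independent. So there is a
closed two-form which vanishes near each $T_j$ and restricts to an area
form on each $A_i$ and $A_i^*$. Adding a small multiple of it, we make
the $A_i$ and $A_i^*$ symplectic, without changing the form near the
$T_j$.

Let $Z$ be the complement of a neighborhood of a regular fiber in an
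elliptic $K3$ surface. We use three standard facts about $Z$. It is
simply connected. It contains a nucleus \cite{GM}, and hence a smoothly
embedded sphere $S_0$ and a class $f$ with $S_0^2=-2$, $S_0\cdot f=1$
and $f^2=0$. Lastly, it is a Lefschetz fibration over a disk with
monodromy $(t_at_b)^{12}$, where $a,b$ are standard curves on the
fiber.

Form the symplectic sum with a $K3$ surface along each $A_i$ and
$A_i^*$. For $j\leq r$, identify $A_j$ with the fiber so that $\mu$
corresponds to $a$. Denote the result by $Y_1$, and the copies of $Z$
in it by $Z_i$ and $Z_i^*$. Since $Z$ is simply connected, each sum
kills exactly the normal closure of the fundamental group of its torus.
Hence $\pi_1(Y_1)=V$, and all loops in $B$ have become trivial.

\begin{lemma}
\label{lemma:Meridian}
The meridian $m_j$ of $T_j$ is null-homotopic in $Y_1-\bigcup T_i$, by
a homotopy which stays away from $Z_1,\dots,Z_r$ and their necks.
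Consequently $\pi_1(Y_1-\bigcup T_i)=V$.
\end{lemma}

\begin{proof}
The torus $c_j^*\times\eta_j$ meets $T_j$ transversally in one point,
and misses the other tori of our list. After puncturing it, we see that
$m_j$ is conjugate to a commutator of two loops, one of which is
$\{x\}\times\eta_j$ for some $x\in c_j^*-c_j$. The surface
$\Sigma-(c_j\cup\mu)$ is connected, so we can move $x$ inside it to a
point of $\mu'$. During this motion $\{x\}\times\eta_j$ misses all the
tori, and at the end it is a push-off of a loop on $A_j^*$. It
therefore bounds a singular disk in $Z_j^*$, and the commutator is
trivial. The last assertion follows because the $m_j$ normally generate
the kernel of $\pi_1(Y_1-\bigcup T_i)\to\pi_1(Y_1)$.
\end{proof}

\subsection{The surgeries}
On $\partial\nu(T_j)$, let $c_j$ and $\theta_j$ also denote the
push-offs of these curves in the product framing, which is the
Lagrangian framing. Luttinger surgery removes a Weinstein neighborhood
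of $T_j$ and glues it back symplectically, so that the new meridian is
$$\ell_j=m_j+\theta_j.$$
Let $Y$ be the result of doing this for $j=1,\dots,r$. The core $R_j$
of the reglued neighborhood is Lagrangian. We equip it with the basis
$c_j,m_j,\ell_j$.

By Lemma~\ref{lemma:Meridian}, both $m_j$ and $\theta_j$ are
null-homotopic in $Y-\bigcup R_i$, and hence so is $\ell_j$. This has
two consequences. First, $\pi_1(Y)=V$. Second, a meridian disk of $R_j$
closes up to a sphere meeting $R_j$ once, so that $[R_j]\neq 0$ in real
homology. Also $b_2^+(Y)>1$, since $Y$ contains at least two disjoint
nuclei.

For $j\leq r$, the neck which joins $Z_j$ to the rest of $Y$ is the
product of $A_j$ with an annulus, carrying a product symplectic form.
Let $m_j'$ be the core circle of the annulus. Then
$$R_j'=\mu\times m_j'$$
is a Lagrangian torus in the neck. We equip it with the basis
consisting of $\mu$, $m_j'$ (both pushed off towards $Z_j$), and its
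own meridian. The pushed-off $m_j'$ is null-homotopic in $Z_j$.

The hypersurface $\Sigma\times\eta_j$ meets $T_j$ and $A_j$
transversally, in copies of $c_j$ and $\mu$, and it misses the other
tori of our list. Removing neighborhoods of these two circles leaves a
three-manifold with boundary tori $c_j\times m_j$ and
$\mu\times m_j'$. The first torus is a section of the circle bundle
$\partial\nu(R_j)\to R_j$, because $c_j,m_j,\ell_j$ is a basis. The
second is parallel to $R_j'$. Adding two collars, we obtain
$N_j\subset Y$ with
$$\partial N_j=R_j\cup R_j'.$$
In particular $[R_j']=\pm[R_j]\neq 0$. Together with
Lemma~\ref{lemma:Meridian}, this shows that the $R_j$ and $R_j'$ form
an admissible system. The curves $m_j$, $\mu$ and $m_j'$ are trivial in
$V$, while $c_j$ represents $u_j$. So the image of $H_1(\partial N_j)$
in $V$ is $\Z u_j$.

\section{Surfaces in $Y$}
\label{sec:Surfaces}

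We now define the classes $\alpha(w)$ and finish the proof of
Proposition~\ref{prop:Model}.

Choose a connected planar subsurface $P\subset B$ which contains
$\lambda_1,\dots,\lambda_r$, misses all the $\theta_i$, and misses
$\theta_i^*$ for $i>r$. For example, join the $\lambda_j$ by a tree of
arcs and take a regular neighborhood. Since $\Sigma'$ misses $\mu'$,
the product $\Sigma'\times P$ is disjoint from all the tori used in
Section~\ref{sec:Construction}. We may therefore regard it as a subset
of $Y^0$, and define
$$\Phi(w)=\sum_{j=1}^r\iota(w_j)\times[\lambda_j]\in H_2(Y).$$
The next two lemmas will allow us to move $w_j$ along $u_j$ at no cost
in genus.

\begin{lemma}
\label{lemma:Relation}
In $H_2(Y)$ we have $\iota(u_j)\times[\lambda_j]=\pm[R_j']$.
\end{lemma}

\begin{proof}
Sliding $\lambda_j$ towards $\theta_j$ carries $c_j\times\lambda_j$ to
the torus $c_j\times\theta_j$ in $\partial\nu(R_j)$. There
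$\theta_j=\ell_j-m_j$. The torus $c_j\times\ell_j$ bounds in
$\nu(R_j)$, and $c_j\times m_j$ is homologous to $\pm R_j'$ by way of
$N_j$.
\end{proof}

\begin{lemma}
\label{lemma:Absorb}
For $j=1,\dots,r$, there is a class $S_j\in H_2(Z_j)$ of square $-2$
such that, for every $t\in\Z$, the class $S_j+t[R_j']$ is represented
by a smoothly embedded sphere in $Z_j$.
\end{lemma}

\begin{proof}
Write a collar of $\partial Z_j$ as $\mu\times T^2\times[0,1]$, where
one circle factor of $T^2$ is $m_j'$. The curve $\mu=a$ occurs at least
twice as a vanishing cycle. So the complement of the collar contains
two disjoint Lefschetz thimbles, with boundaries $\mu\times\{p_1\}$ and
$\mu\times\{p_2\}$ for distinct points $p_1,p_2\in T^2\times\{0\}$. For
any embedded arc $\delta\subset T^2\times[0,1]$ from $p_1$ to $p_2$,
the annulus $\mu\times\delta$ joins the thimbles to form an embedded
sphere. For a short arc this is the usual matching sphere, of square
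$-2$, and we let $S_j$ be its class. Since $T^2\times[0,1]$ is
three-dimensional, every homotopy class of arcs has an embedded
representative. Adding $t$ turns around $m_j'$ to $\delta$ changes the
class of the sphere by $t[\mu\times m_j']$.
\end{proof}

Take $S_0$ and $f$ in the copy $Z_1^*$, and put
$\sigma=S_0+S_1+\dots+S_r$.

\medskip
\noindent{\bf Proof of Proposition~\ref{prop:Model}.}
The classes $\Phi(w),S_0,S_1,\dots,S_r$ are supported in the disjoint
sets $\Sigma'\times P,Z_1^*,Z_1,\dots,Z_r$. This gives (4). As $P$ is
planar, $\Phi(w)^2=0$, and so $\alpha(w)^2=-2r-2$. The $S_j$ are
spherical and $\pi_1(P)$ maps trivially to $V$, so $\alpha(w)$ maps to
zero in $H_2(V)$. This gives (1).

For (3), represent $\iota(w_i)$ by a multicurve $C_i\subset\Sigma'$,
and represent $\alpha(w)$ by the sum of the $C_i\times\lambda_i$ and
the spheres. The spheres miss $N_j$. The curve $\lambda_i$ meets
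$\eta_j$ once if $i=j$, and not at all otherwise. So this cycle meets
$N_j$ transversally in one copy of $\pm C_j$, whose class in $V$ is
$\pm w_j$.

For (2), choose $w_j'=w_j+t_ju_j$ so that $w_1',\dots,w_r'$ have rank
$\rho=\rho(w)$. They lie in a direct summand of $V$ of rank $\rho$. Let
$v_1,\dots,v_\rho$ be a basis of this summand, and write
$w_j'=\sum_in_{ij}v_i$. By Lemma~\ref{lemma:Relation},
\begin{equation}
\label{eq:Decomposition}
\alpha(w)=\sum_{i=1}^{\rho}\iota(v_i)\times
\Big(\sum_jn_{ij}[\lambda_j]\Big)
+S_0+\sum_{j=1}^r\big(S_j\pm t_j[R_j']\big).
\end{equation}
Represent the $\iota(v_i)$ by disjoint simple closed curves
$z_i\subset\Sigma'$, with disjoint neighborhoods $z_i\times[-1,1]$. In
the connected three-manifold $[-1,1]\times P$, choose a knot $k_i$ in
the class $\sum_jn_{ij}[\lambda_j]$. Then the tori
$$z_i\times k_i\subset z_i\times[-1,1]\times P\subset\Sigma'\times P$$
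are embedded and disjoint, and they represent the first sum in
Equation~\eqref{eq:Decomposition}. By Lemma~\ref{lemma:Absorb}, the
remaining terms are represented by embedded spheres in
$Z_1^*,Z_1,\dots,Z_r$. Tubing the $\rho$ tori and the $r+1$ spheres
together in $Y^0$ gives a connected surface of genus $\rho$.
\hfill$\Box$

\section{Locally Flat Spheres}
\label{sec:Spheres}

It remains to prove Proposition~\ref{prop:Spheres}. We use the sphere
embedding theorem of Freedman and Quinn (\cite{FQ}; see also Chapter~20
of \cite{DET}), in the following form. Let $X$ be a four-manifold with
good fundamental group, for instance a finitely generated abelian one,
and let $\lambda$ be the equivariant intersection form on $\pi_2(X)$.
Suppose that $x\in\pi_2(X)$ has vanishing reduced self-intersection
number, and that $\lambda(x,y)=1$ for an immersed sphere $y$ with
trivial normal bundle. Then $x$ is represented by a locally flat
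embedding.

\medskip
\noindent{\bf Proof of Proposition~\ref{prop:Spheres}.}
Since $S_0$ and $f$ are carried by a simply connected submanifold, they
determine elements of $\pi_2(X)$ on which $\lambda$ takes the given
integer values. They span a non-singular, and hence orthogonal, summand
of the $\Z[V]$-module $\pi_2(X)$.

By Hopf's exact sequence $\pi_2(X)\to H_2(X)\to H_2(V)$, the class
$\alpha_0$ is represented by some $x_0\in\pi_2(X)$. Project $x_0$ to
the orthogonal complement of $S_0$ and $f$. The coefficients of the
terms we subtract have augmentation zero, because
$\alpha_0\cdot S_0=\alpha_0\cdot f=0$. So the homology class of $x_0$
is unchanged.

The element $\lambda(x_0,x_0)\in\Z[V]$ is self-conjugate and has
augmentation $\alpha_0^2$. As $V$ has no elements of order two, we can
write
$$\lambda(x_0,x_0)=\alpha_0^2+b+\overline b,$$
where $b\in\Z[V]$ has augmentation zero. Put $x=x_0+S_0-bf$. This
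element represents $\alpha_0+S_0$, and
$$\lambda(x,x)=\alpha_0^2-2\in\Z,\qquad\lambda(x,f)=1.$$
Again because $V$ has no elements of order two, the first equation
implies that the reduced self-intersection number of $x$ vanishes.
Since $f^2$ is even, $f$ is represented by an immersed sphere with
trivial normal bundle, after adding local kinks. The sphere embedding
theorem now applies to $x$.
\hfill$\Box$

\end{document}
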